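\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\gG}{\mathfrak{g}}
\newcommand{\MT}{\operatorname{MT}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Universal degenerations of subvarieties of very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $m$-dimensional subvariety of a very general hypersurface of degree $d$ in $\PP^n$ degenerates onto every hypersurface of degree at most $cd$ in $\PP^{m+1}$, where $c>0$ depends only on $n$. This holds in every characteristic. It gives lower bounds, valid on all subvarieties, for every birational invariant that cannot increase under specialization or generically finite dominant maps. As applications, the Jacobian of every curve on the hypersurface has a simple factor whose dimension is at least of order $d^2$, and for large $d$ no subvariety of dimension at least two has Hodge structure generated by varieties of smaller dimension.
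\end{abstract}

\maketitle

\section{Introduction}\label{sec-introduction}

Following Demailly \cite{Demailly}, a complex projective variety with an ample divisor $H$ is called \emph{algebraically hyperbolic} when there is an $\varepsilon>0$ such that the geometric genus of each of its integral curves $C$ obeys
$$2g(C)-2\geq \varepsilon\cdot\deg_H C.$$
This is one way of saying that all subvarieties of the variety are complicated.

For a very general hypersurface $X\subseteq\PP^n$ of degree $d$, this property is now completely understood. It holds exactly when $d\geq5$ if $n=3$, and when $d\geq 2n-2$ if $n\geq4$. This is the combined work of Clemens \cite{Clemens}, Ein \cite{Ein}, Xu \cite{Xu}, Voisin \cite{Voisin}, Pacienza \cite{Pacienza}, Clemens and Ran \cite{ClemensRan}, Coskun and Riedl \cite{CoskunRiedl}, Yeong \cite{Yeong}, and Lou and Zhao \cite{LouZhao}. Yeong also treated products of projective spaces, and Seo \cite{Seo} finished the classification for complete intersections.

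Behind these results lies a broader question: is every subvariety of $X$ about as complicated as a linear section of the same dimension? It has been studied one invariant at a time. There are results on gonality in \cite{BDELU}, and on degree, genus and gonality in the work of Chen, Church and Zhao \cite{CCZ}, who pose the question for curves. Such numerical bounds do not decide whether the Jacobian of a curve in $X$ can split into small factors, or whether the cohomology of a surface in $X$ can come from abelian varieties. Deligne \cite{DeligneK3} and Schoen \cite{Schoen} answered questions of this kind for $X$ itself. Their arguments use the monodromy of the universal hypersurface, which has no known counterpart for an arbitrary subvariety. Voisin \cite{VoisinNori} used Hodge theory to exclude covering families of varieties with few moduli.

In this paper, we answer the question up to a constant factor in the degree, for all invariants that are monotone under degeneration. Consider the following operation on a variety: view it as the generic member of a family, take an irreducible component of a special member, and pass to the image of that component under a generically finite rational map. We say that $Y$ \emph{degenerates onto} $V$ if finitely many such operations lead from $Y$ to $V$ (see Definition \ref{def-degenerate}). We work over an uncountable algebraically closed field $\Omega$ of any characteristic.

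\begin{theorem}\label{thm-main}
Let $n>m\geq1$ and $a\geq m+3$, and put $d_0=(m+3)^{n-m-1}a$. Let $X$ be one of the following:
\begin{enumerate}
\item a very general hypersurface of degree $d\geq d_0$ in $\PP^n$;
\item a very general member of $|d_1L_1+\cdots+d_sL_s|$ on an $n$-dimensional projective variety $P$, where every $L_i$ is ample and globally generated and every $d_i\geq d_0$;
\item a very general hypersurface of bidegree $(b,c)$ in $\PP^{n_1}\times\PP^{n_2}$, where $n_1+n_2=n$ and $b,c\geq 8d_0$.
\end{enumerate}
Then every $m$-dimensional subvariety of $X$ degenerates onto every integral hypersurface $V\subseteq\PP^{m+1}$ of degree at most $a$.
\end{theorem}

There is no restriction on the degree or the singularities of the subvariety, and it need not move in $X$. Since every variety is birational to a hypersurface, $V$ can have any prescribed birational type once $d$ is large. The linear dependence of $d_0$ on $a$ is optimal: a general plane section of a degree $d$ hypersurface has genus $\binom{d-1}{2}$, and the genus cannot increase in a degeneration.

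Taking $V$ to be very general gives the following consequences.

\begin{theorem}\label{thm-applications}
Keep the notation of Theorem \ref{thm-main} and put $h=\binom{a-1}{m+1}$. Let $Y\subseteq X$ be any subvariety of dimension $m$.
\begin{enumerate}
\item If $m=1$, then the Jacobian of the normalization of $Y$
\begin{enumerate}
\item has a simple isogeny factor of dimension at least $h$, and
\item has $p$-rank at least $h$ when $\Omega$ has characteristic $p>0$.
\end{enumerate}
\item If $\Omega=\CC$ and $\widetilde Y$ is a resolution of $Y$, then
\begin{enumerate}
\item $H^m(\widetilde Y,\QQ)$ has a simple Hodge substructure with $h^{m,0}\geq h$,
\item the part of type $(m,-m)$ of the Lie algebra of the Mumford--Tate group of $H^m(\widetilde Y,\QQ)$ has dimension at least $\binom h2$, and
\item for $m\geq2$, the Hodge structure $H^m(\widetilde Y,\QQ)$ does not belong to the Tannakian category generated by the cohomology of smooth projective varieties of dimension less than $m$.
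\end{enumerate}
\end{enumerate}
\end{theorem}

For a hypersurface of large degree $d$ in a fixed $\PP^n$, we can take $h$ of order $d^{m+1}$. Linear sections show that all four numerical bounds then have the correct order of growth. In particular, no curve in $X$ has a completely decomposable or supersingular Jacobian, and over $\CC$ no subvariety of dimension at least two has Hodge structure of abelian type.

The proof of Theorem \ref{thm-main} uses no differential forms. We degenerate $X$ to a union of $m+3$ cones and show that the limit of $Y$ cannot be made up of rulings. Projecting from one of the vertices then lowers $n$ by one. Unions of two cones were used by Shiffman and Zaidenberg \cite{SZ} to construct hyperbolic surfaces in $\PP^3$, and degenerations to scrolls were used by Ciliberto and Zaidenberg \cite{CZ} to bound the genus of curves on surfaces. The idea of controlling all subvarieties at once by specializing to a well-chosen singular hypersurface appears in Koll\'ar's work \cite{Kollar}.

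\subsection{Organization} We define degenerations and construct the ones we need in \S\ref{sec-setup}. The two tools for the inductive step are developed in \S\ref{sec-tech}. Theorem \ref{thm-main} is proved in \S\ref{sec-main}, and Theorem \ref{thm-applications} in \S\ref{sec-applications}.

\section{Setup}\label{sec-setup}

Varieties are integral. Fix a countable algebraically closed subfield $k\subseteq\Omega$, over which $P$ and the $L_i$ are defined in case (2) of Theorem \ref{thm-main}. Let $E$ be the space of sections of a line bundle on a projective $k$-variety. We call $F\in E\otimes_k\Omega$, and also its zero locus, \emph{generic} if the coordinates of $F$ in a basis of $E$ are algebraically independent over $k$. A very general section is generic. We prove Theorem \ref{thm-main} for every choice of $k$ and every generic $X$.

\begin{definition}\label{def-degenerate}
Let $Y$ be a projective variety over $\Omega$. A \emph{degeneration} of $Y$ consists of
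\begin{enumerate}
\item a discrete valuation ring $R$, essentially of finite type over $k$, with fraction field $K$ and residue field $\kappa$,
\item $k$-embeddings $K\hookrightarrow\Omega$ and $\kappa\hookrightarrow\Omega$, and
\item a flat projective $R$-scheme $\yY$ with $\yY_K\otimes_K\Omega\simeq Y$.
\end{enumerate}
Its \emph{special fiber} is $Y_0=\yY_\kappa\otimes_\kappa\Omega$, which has pure dimension $\dim Y$. Given a projective variety $Y'$ of the same dimension, we write $Y\rightsquigarrow Y'$ if a reduced irreducible component of some special fiber $Y_0$ admits a dominant rational map to $Y'$. We say that $Y$ \emph{degenerates onto} $V$ if there is a finite chain $Y\rightsquigarrow\cdots\rightsquigarrow V$.
\end{definition}

Geometrically, $R$ is the local ring of a $k$-variety $B$ along a prime divisor $D$, and $Y$ and $Y_0$ are the geometric generic fibers of a family over $B$ and over $D$. The next lemma says that a subvariety of a generic hypersurface follows the hypersurface in any prescribed direction.

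\begin{lemma}\label{lem-follow}
Let $E$ be the space of sections of a line bundle on a projective $k$-variety $P$. Let $F\in E\otimes\Omega$ be generic, and let $Y\subseteq\{F=0\}$ be a subvariety. Let $k'\subseteq\Omega$ be finitely generated over $k$, and let $F_0,F_1\in E\otimes k'$. Then $Y$ has a degeneration $\yY\subseteq P_R$ such that
\begin{enumerate}
\item $R$ is a $k'$-algebra and $k'\to\kappa\to\Omega$ is the inclusion, and
\item $\yY$ is integral and $F_0+tF_1+t^2G$ vanishes on $\yY$, for some $G\in E\otimes R$ and some nonzero $t$ in the maximal ideal of $R$.
\end{enumerate}
In particular, $Y_0\subseteq\{F_0=0\}$.
\end{lemma}

\begin{proof}
The field $\Omega$ has infinite transcendence degree over $k$. So we can choose a $k$-embedding $\iota$ of the rational function field $k'(t)$ into $\Omega$ such that the coordinates of $F$ remain algebraically independent over its image. Identify $k'(t)$ with this image and put $G=(F-F_0-tF_1)/t^2$. The coordinates of $G$ are algebraically independent over $k'(t)$.

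Let $K\subseteq\Omega$ be a finitely generated extension of $k'(t)$ over which $G$ and $Y$ are defined. Complete the coordinates of $G$ to a transcendence basis $u$ of $K$ over $k'(t)$. Let $R$ be the localization at a maximal ideal of the integral closure of $k'(u)[t]_{(t)}$ in $K$. By finiteness of integral closure, $R$ is a discrete valuation ring essentially of finite type over $k$. Its residue field is finitely generated over $k'$, so the original inclusion of $k'$ in $\Omega$ extends to $\kappa$. Take $\yY$ to be the closure in $P_R$ of the $K$-model of $Y$.
\end{proof}

\section{Proof techniques}\label{sec-tech}

The goal of this section is the following inductive step.

\begin{proposition}\label{prop-step}
Let $1\leq m\leq n-2$ and $r=m+3$. Let $d=a_1+\cdots+a_r$ with every $a_i\geq n+1$. Let $Y$ be an $m$-dimensional subvariety of a generic hypersurface of degree $d$ in $\PP^n$. Then $Y\rightsquigarrow Y'$, where $Y'$ is an $m$-dimensional subvariety of a generic hypersurface of degree $a_i$ in $\PP^{n-1}$ for some $i$.
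\end{proposition}

In \S\ref{sec-saturated}, we show that a closed subset of a generic hypersurface has dimension at least $m$ if it is a union of fibers for $m+2$ independent projections. In \S\ref{sec-cones}, we show that a limit of $Y$ made up of rulings would produce such a subset of dimension $m-1$.

\subsection{Saturated subsets}\label{sec-saturated}

Throughout \S\ref{sec-saturated}, $W=\{g=0\}\subseteq\PP^N$ is a generic hypersurface of degree $e\geq N+2$, with $N\geq2$. Note that $W$ contains no $k$-point.

\begin{lemma}\label{lem-three}
Every line through a $k$-point $q\in\PP^N$ meets $W$ in at least three distinct points.
\end{lemma}

\begin{proof}
The binary forms of degree $e$ with at most two distinct roots, together with zero, make up a closed subset of dimension $3$, hence of codimension $e-2$. Restriction of forms to a line is a surjective linear map, and the lines through $q$ depend on $N-1<e-2$ parameters. So the forms violating the conclusion lie in a proper closed subset defined over $k$, which does not contain $g$.
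\end{proof}

\begin{definition}\label{def-saturated}
Let $q$ be a $k$-point of $\PP^N$. A subset $S\subseteq W$ is \emph{$q$-saturated} if $W\cap\ell\subseteq S$ for every line $\ell$ through $q$ that meets $S$.
\end{definition}

\begin{lemma}\label{lem-finite}
Let $q\neq q'$ be $k$-points. A finite set $S\subseteq W$ that is both $q$-saturated and $q'$-saturated lies on the line through $q$ and $q'$.
\end{lemma}

\begin{proof}
Choose coordinates $(x,y,z)$ over $k$, with $z=(z_1,\ldots,z_{N-1})$, such that $q=(1,0,0)$ and $q'=(0,1,0)$. Let $c$ and $c'$ be the coefficients of $x^e$ and $y^e$ in $g$, and let $k_1$ be the field generated over $k$ by the other coefficients. The order of vanishing at $c=c'=0$ defines a non-archimedean absolute value on $k_1(c,c')$ that is trivial on $k_1$ and has $|c|=|c'|=1/2$. Extend it to $\Omega$, and denote the maximum norm of a vector by $\|\cdot\|$.

We claim that for every $(y,z)\neq0$ there is an $x\in\Omega$ with
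\begin{equation}\label{eqn-expand}
g(x,y,z)=0\qquad\text{and}\qquad |x|>\|(y,z)\|.
\end{equation}
By homogeneity we may assume $\|(y,z)\|=1$. Write
$$g=cx^e+g_1(y,z)x^{e-1}+\cdots+g_e(y,z).$$
Since $N<e$, the forms $g_1,\ldots,g_N$ have their coefficients in $k_1$. They are $N$ forms in $N$ variables with algebraically independent coefficients, so they have no nontrivial common zero over any extension of $k_1$. Applying this to the residue field, we get $|g_i(y,z)|=1$ for some $i$. But $g_i(y,z)$ is $\pm c$ times an elementary symmetric function of the roots of $g(\cdot,y,z)$. If all these roots had absolute value at most $1$, we would have $|g_i(y,z)|\leq1/2$. This proves the claim, which holds equally with $x$ and $y$ exchanged.

Suppose that $S$ has a point off the line $\{z=0\}$, and fix the vector $z\neq0$ in one representative of it. The set of pairs $(x,y)$ such that $(x,y,z)$ represents a point of $S$ is finite and nonempty. Choose a pair for which $M=\|(x,y,z)\|$ is largest. Then $M=\|(y,z)\|$ or $M=\|(x,z)\|$. In the first case, (\ref{eqn-expand}) gives a point $(x',y,z)$ of $W$ with $|x'|>M$. This point lies in $S$ because $S$ is $q$-saturated, contradicting the choice of $M$. The second case is the same with $q'$ in place of $q$.
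\end{proof}

\begin{lemma}\label{lem-dimension}
Let $q_1,\ldots,q_s$ be linearly independent $k$-points, with $s\geq3$. If a nonempty closed set $S\subseteq W$ is $q_i$-saturated for every $i$, then $\dim S\geq s-2$.
\end{lemma}

\begin{proof}
We use induction on $s$. Let $s=3$. If $S$ were finite, then by Lemma \ref{lem-finite} it would lie on both of the lines $q_1q_2$ and $q_1q_3$. These meet only at $q_1\notin W$. So $\dim S\geq1$.

Let $s\geq4$, and let $\Pi$ be the span of $q_1,\ldots,q_{s-1}$. A line through $q_s$ meets $\Pi$ in at most one point. So Lemma \ref{lem-three} and $q_s$-saturation show that $S\setminus\Pi$ is nonempty. For $i<s$, this set is $q_i$-saturated, because a line through $q_i$ that is not contained in $\Pi$ meets $\Pi$ only at $q_i\notin W$.

The projection $\pi:W\to\PP^{N-1}$ from $q_i$ is finite and flat, hence open. Therefore $\overline{\pi^{-1}(A)}=\pi^{-1}(\overline A)$ for every subset $A$. It follows that the closure $S'$ of $S\setminus\Pi$ is also $q_i$-saturated for $i<s$. By induction, $\dim S'\geq1$.

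No component of $S'$ lies in $\Pi$, so a general hyperplane $H\supseteq\Pi$ contains no component of $S'$. Then $S'\cap H$ is nonempty, has dimension at most $\dim S-1$, and is $q_i$-saturated for $i<s$. By induction again, $\dim S-1\geq s-3$.
\end{proof}

\subsection{Unions of cones}\label{sec-cones}

We now take up the notation of Proposition \ref{prop-step}. Since $r\leq n+1$, we can choose linearly independent $k$-points $p_1,\ldots,p_r\in\PP^n$ outside the hyperplane $H_\infty=\{x_0=0\}$. Let $\pi_i:\PP^n\dashrightarrow\PP^{n-1}$ be the projection from $p_i$. Choose a generic hypersurface $W_i\subseteq\PP^{n-1}$ of degree $a_i$, and let $X_i=\{f_i=0\}$ be the cone over $W_i$ with vertex $p_i$. For $j\neq i$, the point $\pi_i(p_j)$ is a $k$-point, so $p_j\notin X_i$. As $a_i\geq n+1$, the results of \S\ref{sec-saturated} apply to each $W_i$.

Apply Lemma \ref{lem-follow} with $F_0=f_1\cdots f_r$ and $F_1=-x_0^d$, where $k'$ is generated by the coefficients of the $f_i$. We obtain a degeneration $\yY\subseteq\PP^n_R$ of $Y$ on which
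\begin{equation}\label{eqn-family}
f_1\cdots f_r=t\,(x_0^d-tG).
\end{equation}
Let $Y_i$ be the union of those irreducible components of the special fiber $Y_0$ that lie in $X_i$. Then $Y_0=Y_1\cup\cdots\cup Y_r$ as sets.

The following is a set-theoretic version, in any dimension, of the familiar matching condition for limits of curves.

\begin{lemma}[cf.\ \S2.1 in \cite{CCZ}]\label{lem-matching}
For every $j$, we have $(Y_0\cap X_j)\setminus H_\infty\subseteq Y_j$.
\end{lemma}

\begin{proof}
Let $u$ be a point of the left-hand side, and let $\bar u$ be its image in $\yY_\kappa$. Work in the chart $x_0=1$. By (\ref{eqn-family}), $f_j$ divides $t$ in the Noetherian local domain $\OO_{\yY,\bar u}$, and it is not a unit there. By Krull's principal ideal theorem, a minimal prime over $f_j$ has height one. This prime contains $t\neq0$, so it defines an irreducible component of $\yY_\kappa$ through $\bar u$ on which $f_j$ vanishes. The base change of that component to $\Omega$ contains $u$ and is a union of components of $Y_0$ lying in $X_j$.
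\end{proof}

\begin{lemma}\label{lem-rulings}
Suppose that for every $i$, the set $Y_i$ is a (possibly empty) union of lines through $p_i$. Then the closed set $S=\pi_1(Y_1\setminus\{p_1\})\subseteq W_1$ is $\pi_1(p_j)$-saturated for every $j\neq1$.
\end{lemma}

\begin{proof}
Let $\ell\subseteq Y_1$ be a line through $p_1$, and let $\Lambda$ be the plane spanned by $\ell$ and $p_j$. We must show that every line $\ell'\subseteq X_1\cap\Lambda$ through $p_1$ lies in $Y_1$.

The image of $\Lambda$ under $\pi_j$ is a line through the $k$-point $\pi_j(p_1)$. By Lemma \ref{lem-three}, $X_j\cap\Lambda$ contains at least three lines through $p_j$. These meet $H_\infty$ in distinct points. So one of them, say $\mu$, contains neither $\ell\cap H_\infty$ nor $\ell'\cap H_\infty$. The points $u=\ell\cap\mu$ and $u'=\ell'\cap\mu$ therefore lie outside $H_\infty$.

Since $u\in Y_0\cap X_j$, Lemma \ref{lem-matching} gives $u\in Y_j$. Also $u\neq p_j$, because $u\in X_1$. Hence $\mu\subseteq Y_j$. Now $u'\in Y_0\cap X_1$, so Lemma \ref{lem-matching} gives $u'\in Y_1$. Also $u'\neq p_1$, because $u'\in X_j$. Hence $\ell'\subseteq Y_1$.
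\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-step}]
Suppose that for every $i$, every component of $Y_i$ is a cone with vertex $p_i$. After renumbering, $Y_1$ is nonempty. Then $S=\pi_1(Y_1\setminus\{p_1\})$ is a nonempty closed subset of $W_1$ of dimension $m-1$. By Lemma \ref{lem-rulings}, it is saturated for the $m+2$ linearly independent $k$-points $\pi_1(p_2),\ldots,\pi_1(p_r)$. Lemma \ref{lem-dimension} gives $\dim S\geq m$, a contradiction.

Hence, for some $i$, there is a component $Z$ of $Y_i$ that is not a cone with vertex $p_i$. The closure $Y'\subseteq W_i$ of $\pi_i(Z\setminus\{p_i\})$ then has dimension $m$, and $Y\rightsquigarrow Y'$.
\end{proof}

\begin{remark}\label{rmk-number}
The argument needs all $m+3$ cones. With only $m+2$, the section of the hypersurface by the span of the vertices has dimension $m$, and its limit consists entirely of rulings.
\end{remark}

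\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

\subsection{Proof of Theorem \ref{thm-main}(1)}

Fix $m$ and $a$, put $r=m+3$, and use induction on $n$. Let $Y\subseteq X$ be a subvariety of dimension $m$.

\textbf{Case 1:} Suppose that $n=m+1$. Then $Y=X$ and $d\geq a$. Let $v$ be an equation of $V$, and apply Lemma \ref{lem-follow} with $F_0=v\,x_0^{d-\deg v}$ and $F_1=0$. The hypersurface $\{F_0+t^2G=0\}$ is flat over $R$ with generic fiber $X$, so it equals $\yY$. Its special fiber has $V$ as a component. Thus $Y\rightsquigarrow V$.

\textbf{Case 2:} Suppose that $n\geq m+2$. Since $d\geq r^{n-m-1}a$, we can write $d=a_1+\cdots+a_r$ with
$$a_i\geq r^{n-m-2}a\geq r^{n-m-1}\geq r+(n-m-2)=n+1.$$
By Proposition \ref{prop-step}, $Y\rightsquigarrow Y'$ for an $m$-dimensional subvariety $Y'$ of a generic hypersurface in $\PP^{n-1}$ of degree at least $r^{(n-1)-m-1}a$. By induction, $Y'$ degenerates onto $V$. Hence so does $Y$. \qed

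\subsection{Proof of Theorem \ref{thm-main}(2)}

For each $i$, choose $n+1$ sections of $L_i$ over $k$ with no common zero. Since $L_i$ is ample, they define a finite surjective morphism $\varphi_i:P\to\PP^n$. Let $A_i$ be a generic form of degree $d_i$ on $\PP^n$. Apply Lemma \ref{lem-follow} to $Y\subseteq X$ with $F_0=\prod_i\varphi_i^*A_i$ and $F_1=0$. Any component $Z$ of the special fiber lies in $\{\varphi_i^*A_i=0\}$ for some $i$. So $Y\rightsquigarrow\varphi_i(Z)$, and $\varphi_i(Z)$ is an $m$-dimensional subvariety of $\{A_i=0\}$. We conclude by part (1). \qed

\subsection{Proof of Theorem \ref{thm-main}(3)}

We may assume $8d_0\leq b\leq c$. By part (2), it is enough to write $(b,c)$ as a combination of pairs of positive integers with integer coefficients at least $d_0$.

\textbf{Case 1:} Suppose that $c\leq 3b/2$. Then we use
$$(b,c)=(2b-c-3d_0)\cdot(1,1)+(d_0+c-b)\cdot(1,2)+d_0\cdot(2,1).$$

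\textbf{Case 2:} Suppose that $c>3b/2$. Write $c=qb+\rho$ with integers $q\geq2$ and $|\rho|\leq b/2$, and put $\rho^\pm=\max\{\pm\rho,0\}$. Then we use
$$(b,c)=(d_0+\rho^-)\cdot(1,q-1)+(b-2d_0-|\rho|)\cdot(1,q)+(d_0+\rho^+)\cdot(1,q+1).$$
In both cases, every coefficient is at least $d_0$ because $b/2\geq4d_0$. \qed

\section{Proof of Theorem \ref{thm-applications}}\label{sec-applications}

In view of Theorem \ref{thm-main}, it suffices to show that each invariant cannot increase under $\rightsquigarrow$, and to evaluate it on a very general hypersurface $V\subseteq\PP^{m+1}$ of degree $a$. The geometric genus of $V$ is $h$.

\subsection{Proof of Theorem \ref{thm-applications}(1)}

Write $J(Y)$ for the Jacobian of the normalization of a curve $Y$.

\begin{lemma}\label{lem-jacobian}
Suppose that $Y\rightsquigarrow Y'$ are curves. Then the largest dimension of a simple factor of $J(Y')$ is at most that of $J(Y)$. In characteristic $p>0$, the same inequality holds for the $p$-rank.
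\end{lemma}

\begin{proof}
Let $Z$ be a component of a special fiber that dominates $Y'$. Then $J(Y')$ is a quotient of $J(Z)$, and we may assume that $Z$ has positive geometric genus. After a finite extension of $R$, the normalization of $Y$ has a regular semistable model, and $J(Y)$ is isogenous to a product of absolutely simple abelian varieties $A_i$, all with semiabelian reduction.

Curves that are exceptional over a regular model are rational. So $Z$ is dominated by a component of the geometric special fiber of the semistable model. Therefore $J(Z)$ is an isogeny factor of the abelian part $B$ of the reduction of $J(Y)$ \cite[\S9.2 and \S9.5]{BLR}. The abelian variety $B$ is isogenous to the product of the abelian parts of the reductions of the $A_i$, and these have dimension at most $\dim A_i$. This proves the first statement.

The $p$-torsion of the semiabelian model of $J(Y)$ is separated, quasi-finite and flat over $R$. So its geometric generic fiber has at least as many points as its geometric special fiber. The latter surjects onto $B[p](\Omega)$, which proves the second statement.
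\end{proof}

The Jacobian of a very general plane curve of degree $a$ is simple, because the geometric monodromy of the family of smooth plane curves is Zariski dense in the symplectic group \cite[Th\'eor\`eme 4.4.1]{WeilII}. In positive characteristic it is also ordinary \cite{Illusie}. Both invariants in Lemma \ref{lem-jacobian} thus equal $h$ for $V$. \qed

\subsection{Proof of Theorem \ref{thm-applications}(2)}

Let $\Omega=\CC$. The \emph{Mumford--Tate group} $\MT(H)\subseteq GL(H)$ of a rational mixed Hodge structure $H$ is the Tannaka group of the category that $H$ generates. Its Lie algebra $\gG(H)$ is a mixed Hodge substructure of $\End(H)$. For every object $U$ of this category, there is a surjection of mixed Hodge structures $\gG(H)\to\gG(U)$. Put
$$\sigma(H)=\max\{\dim F^mU_\CC\mid U\text{ is a simple subquotient of }H\},\qquad \lambda(H)=\dim F^m\gG(H)_\CC.$$
Neither number increases on passing to a subquotient. The use of the Hodge types of $\gG(H)$ as an obstruction is due to Deligne \cite[\S7]{DeligneK3} and Schoen \cite{Schoen}.

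For an $m$-dimensional variety $Y$, define $\sigma(Y)$ and $\lambda(Y)$ using $H=H^m(\widetilde Y,\QQ)$. These are the quantities in (a) and (b). Let $T(Y)\subseteq H$ be the sum of the simple substructures with $h^{m,0}\neq0$. An endomorphism of $H_\CC$ of type $(m,-m)$ is determined by its restriction to $H^{0,m}$, so both numbers can be computed on $T(Y)$. A generically finite dominant rational map $Y\dashrightarrow Y'$ induces an injection $T(Y')\to T(Y)$, which is an isomorphism if the map is birational. Hence $\sigma$ and $\lambda$ are birational invariants, and they do not increase under such maps.

By a \emph{Hodge tensor} we mean a morphism from $\QQ(0)$ to some $H^{\otimes i}\otimes(H^\vee)^{\otimes i}$. If $H$ is polarizable of weight $m$, then $\MT(H)$ is reductive and is the stabilizer of finitely many Hodge tensors. We call such a finite collection \emph{defining} if it also includes the projectors of a decomposition of $H$ into simple summands.

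\begin{lemma}\label{lem-tensors}
Consider a polarizable variation of Hodge structure of weight $m$ on a connected base. Suppose that a defining collection $u$ of one fiber $H$ extends to flat sections that are Hodge tensors everywhere. Let $H'$ be another fiber, or a limit mixed Hodge structure of the variation along a punctured disc. Then $\sigma(H')\leq\sigma(H)$ and $\lambda(H')\leq\lambda(H)$.
\end{lemma}

\begin{proof}
The formation of limit mixed Hodge structures is functorial, commutes with tensor operations, and preserves $\dim F^m$ \cite{Schmid}. So in both cases $u$ consists of Hodge tensors of $H'$. The projectors split $H'$ into summands with $\dim F^m\leq\sigma(H)$, which gives the first inequality.

The endomorphisms annihilating $u$ form a subvariation whose fiber at the given point is $\gG(H)$. Since $\MT(H')$ fixes $u$, the corresponding substructure of $\End(H')$ contains $\gG(H')$. This gives the second inequality.
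\end{proof}

\begin{lemma}\label{lem-field}
After enlarging the countable field $k$, the numbers $\sigma(Y)$ and $\lambda(Y)$ are unchanged when $Y$ is conjugated by an element of $\Aut(\CC/k)$.
\end{lemma}

\begin{proof}
All smooth projective $m$-folds occur in countably many smooth projective families over smooth $\overline\QQ$-varieties $B$. Let $b\in B(\CC)$, and let $u$ be a defining collection at $b$. By the theorem of Cattani, Deligne and Kaplan \cite{CDK}, the connected component through $(b,u)$ of the locus of Hodge tensors is algebraic and finite over $B_\CC$. There are only countably many such components. By Lemma \ref{lem-tensors}, the values of $\sigma$ and $\lambda$ on this component are at most their values at $b$. Hence, for every integer $c$, the subsets $\{\sigma\leq c\}$ and $\{\lambda\leq c\}$ of $B(\CC)$ are countable unions of subvarieties. Enlarge $k$ so that all these subvarieties are defined over it.
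\end{proof}

We fix such a field $k$. It is chosen independently of $X$.

\begin{lemma}\label{lem-hodge}
If $Y\rightsquigarrow Y'$, then $\sigma(Y')\leq\sigma(Y)$ and $\lambda(Y')\leq\lambda(Y)$.
\end{lemma}

\begin{proof}
Spread the degeneration out to a flat projective family over a smooth $k$-variety $B$. The embeddings in Definition \ref{def-degenerate} give points $b_1,b_0\in B(\CC)$ with fibers $Y$ and $Y_0$, and $b_1$ lies over the generic point of $B$. Let $Z$ be a component of $Y_0$ that dominates $Y'$.

Pull the family back to a smooth connected curve $C\to B_\CC$ whose image contains $b_0$ and $b_1$. Over a dense open subset of $C$ it has a simultaneous resolution, and we consider the variation given by $H^m$. A very general point $b\in C$ lies over the generic point of $B$, so its fiber is conjugate to $Y$ under $\Aut(\CC/k)$. By Lemma \ref{lem-field}, that fiber has the same invariants as $Y$. The Hodge tensors at $b$ remain Hodge under parallel transport. They have finite monodromy orbits, because the polarization is definite on them. After a finite base change, we may therefore assume that a defining collection at $b$ extends as in Lemma \ref{lem-tensors}. By semistable reduction, we may also assume that the family is dominated by a model whose fiber over $b_0$ is a reduced simple normal crossing divisor $\bigcup D_j$. Some $D_j$ dominates $Z$.

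Let $H_{\lim}$ be the limit mixed Hodge structure at this fiber. By Steenbrink's weight spectral sequence \cite{Steenbrink}, $\operatorname{Gr}^W_mH_{\lim}$ is the middle cohomology of a complex of polarizable Hodge structures
$$E_1^{-1,m}\longrightarrow E_1^{0,m}\longrightarrow E_1^{1,m}.$$
The middle term has $\bigoplus_jH^m(D_j)$ as a summand. The outer terms are sums of groups $H^{m-2i}(D)(-i)$, where $i\geq0$ and $D$ is a stratum of dimension less than $m$. They have no part of type $(m,0)$. It follows that $T(D_j)$, and hence $T(Y')$, is a subquotient of $H_{\lim}$. Lemma \ref{lem-tensors} now gives both inequalities.
\end{proof}

Since $a\geq m+3$, the Zariski closure of the monodromy group of degree $a$ hypersurfaces in $\PP^{m+1}$ contains the symplectic group of the primitive cohomology for odd $m$, and its special orthogonal group for even $m$ \cite{Beauville}. For very general $V$, the Mumford--Tate group contains a finite index subgroup of the monodromy group \cite[Proposition 7.5]{DeligneK3}. So the primitive cohomology of $V$ is simple, and $\sigma(V)=h$. The part of type $(m,-m)$ of the symplectic or orthogonal Lie algebra is isomorphic to $\operatorname{Sym}^2H^{m,0}$ or $\bigwedge^2H^{m,0}$ respectively, so $\lambda(V)\geq\binom h2$. Theorem \ref{thm-main} and Lemma \ref{lem-hodge} give (a) and (b).

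For (c), let $H'=\bigoplus_iH^{j_i}(Z_i,\QQ)$ be a finite sum, where the $Z_i$ are smooth and projective of dimension less than $m$. Then $\gG(H')\subseteq\bigoplus_i\End(H^{j_i}(Z_i,\QQ))$, so $\lambda(H')=0$. Hence $\lambda$ vanishes on the Tannakian category generated by $H'$. On the other hand $h\geq3$, so $\lambda(Y)>0$ by (b). \qed

\begin{remark}\label{rmk-open}
Each use of Proposition \ref{prop-step} divides the degree by $m+3$. So while $d_0$ is linear in $a$, it is exponential in the codimension of $Y$. In particular, Theorem \ref{thm-main} does not recover the sharp thresholds for algebraic hyperbolicity recalled in \S\ref{sec-introduction}. We do not know whether $(m+3)^{n-m-1}$ can be replaced by a polynomial in $n$.
\end{remark}

\end{document}
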